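\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newdefinition{rem}{Remark}
\newdefinition{defi}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\begin{frontmatter}

\title{Meromorphically integrable homogeneous potentials with a Darboux point of small eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combot proved that an integrable planar homogeneous potential of degree $k\neq -2,0,2$ having a Darboux point of eigenvalue $k$ is invariant by rotation. We extend this theorem to all dimensions, and in the plane we find every integrable potential of degree $k\geq 3$ having a Darboux point of eigenvalue at most $k$. Three classifications of integrable homogeneous potentials follow: the real analytic ones of negative degree $k\neq-2$ in any dimension, the planar real analytic ones of degree $k\geq 3$, and the planar complex polynomial ones of every degree. In each case the known examples are the only ones.
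\end{abstract}

\end{frontmatter}

\section{Introduction}

We consider the Hamiltonians
$$H=\frac12\sum_{i=1}^n p_i^2+V(q),\qquad n\geq 2,$$
where $V$ is homogeneous of degree $k\in\Z$, and we ask which of them are integrable. The Morales--Ramis table \cite{MR} restricts the eigenvalues of the Hessian of $V$ at Darboux points. In the plane, Combot \cite{C13} settled the eigenvalue $k$, which corresponds to a multiple Darboux point, and deduced the classification of real analytic potentials of negative degree (for $k=-1$ see \cite{C16}). He raised the questions of positive degrees and of higher dimensions.

For planar polynomial potentials the problem is older. Direct searches found all cases with a first integral of degree at most $4$ in the momenta \cite{Hie,NY,NMP}. Without such a bound, degrees $3$ and $4$ are classified in \cite{MP3,MP4,LMV}, and monomials in $q_1\pm iq_2$ in \cite{CMP}. Bostan, Combot and Safey El Din \cite{BCS} computed necessary conditions up to degree $9$, leaving undecided candidates from degree $5$ on. To our knowledge, no classification was available for any degree $k\geq5$.

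As in \cite{C12,C13}, the potential may be multivalued. It is a holomorphic function on a connected manifold $\Omega$, equipped with a local biholomorphism $q:\Omega\to\C^n$ and an action of $\C^*$ which multiplies $q$ by $\alpha^N$ and $V$ by $\alpha^{Nk}$, for some $N\geq1$. We put $r^2=\sum q_i^2$. We call $V(q)$ and $aV(Rq)$ \emph{equivalent} if $a\neq0$ and $R\in O(n,\C)$.

\begin{defi}
The potential $V$ is \emph{(meromorphically) integrable} if it has $n$ independent first integrals in involution, meromorphic on $\C^n\times\Omega$. A \emph{Darboux point} is a point $c$ with $r^2(c)\neq0$ and $\nabla V(c)=\alpha c$, $\alpha\neq0$. Its \emph{eigenvalues} are those of the restriction of $\frac k\alpha\nabla^2V(c)$ to $c^\perp$.
\end{defi}

Our results are as follows.

\begin{thm}\label{T1}
Let $n=2$ and $k\geq3$. If $V$ is integrable and has a Darboux point of eigenvalue $\lambda\leq k$, then $V$ is equivalent to one of
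\begin{gather}
r^k,\qquad q_1^k+\kappa q_2^k,\qquad \frac{(q_1+r)^{k+1}+\kappa(q_1-r)^{k+1}}{r}\qquad(\kappa\in\C),\label{sep}\\
16q_1^3+3q_1q_2^2,\qquad 8q_1^4+6q_1^2q_2^2+q_2^4,\label{exc}\\
q_1^3+\tfrac12q_1q_2^2+\tfrac{i\sqrt3}{18}q_2^3.\label{cub}
\end{gather}
\end{thm}

\begin{thm}\label{T2}
Let $n\geq2$ and $k\neq-2,0$. Let $c$ be a Darboux point at which $\frac k\alpha\nabla^2V(c)=k\,\mathrm{Id}$ on $c^\perp$. If $k\in\{-1,2\}$ and $n\geq3$, assume also that $c$ is real and that $V$ is real near $c$. If $V$ is integrable, then $V=ar^k$.
\end{thm}

\begin{thm}\label{T3}
Let $V\neq0$ be real analytic on $\R^n\setminus\{0\}$ and homogeneous of degree $k$.
\begin{itemize}
\item[(a)] For $k<0$, $k\neq-2$ and any $n\geq2$, $V$ is integrable if and only if $V=ar^k$.
\item[(b)] For $k\geq3$ and $n=2$, $V$ is integrable if and only if it is equivalent to a potential \eqref{sep} or \eqref{exc}, with $a,R,\kappa$ real.
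\end{itemize}
\end{thm}

\begin{thm}\label{T4}
Let $V\in\C[q_1,q_2]$ be nonzero and homogeneous of degree $k\geq3$. Put $z=q_1+iq_2$ and $w=q_1-iq_2$. There is a first integral meromorphic on $\C^4$ and independent of $H$ if and only if $V$ is equivalent to one of
$$r^k\ (k\hbox{ even}),\qquad q_1^k+\kappa q_2^k,\qquad \frac{(q_1+r)^{k+1}-(q_1-r)^{k+1}}{r},$$
$$z^{k-1}(\kappa z+\kappa'w),\qquad z^5w^2,$$
or to one of the three potentials \eqref{exc}, \eqref{cub}.
\end{thm}

Theorem \ref{T2} for $n=2$, $k\neq2$ is the main theorem of \cite{C13}. In Theorem \ref{T3}, $\Omega$ is the product of $\C^*$ with an arbitrarily small complex neighbourhood of the unit sphere. Polynomials of degree at most $2$ give linear systems, so Theorem \ref{T4} settles all degrees. Every potential listed above is known to be integrable: see \cite{NMP} for $z^5w^2$ and \cite{Hie} for the others. Only necessity has to be proved.

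The article is organized in three steps.
\begin{itemize}
\item Section 2 recalls the Morales--Ramis table and explains why eigenvalues at most $k$ are the relevant ones.
\item Section 3 deduces Theorems \ref{T3} and \ref{T4} from Theorems \ref{T1} and \ref{T2}.
\item Section 4 proves Theorems \ref{T1} and \ref{T2}. The rigidity strategy, which compares $V$ with an integrable model at the first order where they differ, comes from \cite{C13,C16}. We add an obstruction at order $3$ or $4$ valid for all eigenvalues with finite monodromy, and we compare it with a residue at the origin.
\end{itemize}

\section{The Morales--Ramis table and Darboux points}

\subsection{The Morales--Ramis table}

We parametrize an eigenvalue by $\delta$, defined up to sign by
$$\lambda=\frac{k^2\delta^2}{2}-\frac{(k-2)^2}{8}.$$

\begin{thm}[Morales--Ramis \cite{MR}; see \cite{C12} for multivalued potentials]\label{TMR}
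If $V$ is integrable and $k\neq-2,0,2$, then for each eigenvalue at a Darboux point, $\delta$ or $-\delta$ is congruent modulo $1$ to an entry of the table
\begin{center}
\begin{tabular}{|l|l|}\hline
reducible & $1/2+1/k$\\
dihedral & $1/2$\\
tetrahedral & $1/3$ if $|k|=3$\\
octahedral & $1/4$ if $|k|=3$;\quad $1/3$ if $|k|=4$\\
icosahedral & $1/5,\ 2/5$ if $|k|=3$;\quad $1/3,\ 2/5$ if $|k|=5$\\\hline
\end{tabular}
\end{center}
\end{thm}

For $k\geq3$, the names describe the projective monodromy group $G$ of the hypergeometric equation with exponent differences $1/k,1/2,\delta$. In the last four rows, $G$ is finite, it has no fixed point on $\mathbb{P}^1$, and $\lambda>0$. In the last three rows, its smallest orbit has $4$, $6$ and $12$ points respectively.

\subsection{Small eigenvalues}

The next statement shortens the table. It is proved in Section \ref{mono}.

\begin{prop}\label{P1}
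If $n=2$, $k\geq3$ and $V$ is integrable, then no Darboux point is octahedral or icosahedral.
\end{prop}

The values $\delta=\frac12-\frac1k,\ \frac12,\ \frac12+\frac1k,\ \frac32-\frac1k$ give $\lambda=0,\ \frac{k-1}2,\ k,\ k(k-1)$. The eigenvalues of an integrable potential are therefore real and satisfy the following.
\begin{itemize}
\item[(E1)] If $k<0$ and $k\neq-2$, then $\lambda\geq k$.
\item[(E2)] If $n=2$, $k\geq3$ and $\lambda\leq k$, then $\lambda\in\{0,\frac{k-1}2,k\}$, or $k=3$ and $\delta=\pm\frac13,\pm\frac23$.
\item[(E3)] If $n=2$, $k\geq4$ and $\lambda>k$, then $\lambda\geq k(k-1)$.
\end{itemize}

\subsection{Motivations}

Write $V=r^kU$, with $U$ a function on the unit sphere. The Darboux directions are the critical points of $U$ with $U\neq0$, and the eigenvalues there are those of $k+\nabla^2U/U$. For a real potential, a maximum of $|U|$ therefore has all its eigenvalues at most $k$. This observation is used in \cite{C13,C16}.

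For complex polynomials, the relation of Maciejewski and Przybylska \cite{MP4} plays the same role. Let
\begin{equation}\label{poly}
V=\sum_{l=l_0}^{l_1}c_lz^{k-l}w^l,\qquad c_{l_0}c_{l_1}\neq0.
\end{equation}
Assume that $l_0,l_1\neq k/2$ and that no Darboux point has eigenvalue $k$. There are at most $l_1-l_0$ Darboux directions. Summing the residues of $U(\theta)\,d\theta/U'(\theta)$ in the variable $e^{2i\theta}$ gives, as in \cite[Theorem 3]{BCS},
\begin{equation}\label{rel}
\sum_i\frac1{\lambda_i-k}=\frac{l_1-l_0}{(k-2l_0)(k-2l_1)}.
\end{equation}

\subsection{Beta integrals}\label{beta}

We will repeatedly show that forms are not exact, as in \cite{C13}, by means of the Beta function. Let $\alpha,\beta\in\mathbb{Q}\setminus\Z$. The Pochhammer loop is the commutator of loops around $0$ and $1$, so it closes on every abelian cover of $\C\setminus\{0,1\}$. The integral of $s^{\alpha-1}(1-s)^{\beta-1}ds$ along it is $\mathrm{B}(\alpha,\beta)$ times a nonzero constant depending only on $\alpha,\beta$ modulo $1$. It vanishes only when $\alpha+\beta\in\{0,-1,-2,\dots\}$.

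Moreover, suppose that an automorphism of a curve multiplies two non-exact forms by different constants. Then their cohomology classes are independent, so their periods along two suitable loops have a nonzero determinant.

\section{Theorems \ref{T1} and \ref{T2} imply Theorems \ref{T3} and \ref{T4}}

\subsection{Real analytic potentials}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $V$ be integrable, and let $c$ be a maximum of $|U|$ on the real sphere. It is a Darboux point with real symmetric Hessian and eigenvalues at most $k$. In case (a) they all equal $k$ by (E1), and Theorem \ref{T2} applies. In case (b) Theorem \ref{T1} applies. Its proof identifies $V$ near $c$ after the normalization of Section \ref{red}, which is real here. So $\kappa$ is real and \eqref{cub} cannot occur. The identity obtained near $c$ extends to $\R^n\setminus\{0\}$ by analyticity.
\end{proof}

\subsection{Polynomial potentials}

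Two families escape relation \eqref{rel}, and we treat them first.

\begin{lem}\label{Lrad}
If $k\geq4$ is even and $l_0<l_1=k/2$ in \eqref{poly}, then every rational first integral is a function of $H$.
\end{lem}

\begin{proof}
We use Poincar\'e's perturbation method. Expand rational functions in Laurent series under the rotations $(z,w)\mapsto(\epsilon z,w/\epsilon)$, and call the exponent of $\epsilon$ the weight. After scaling, $H=H_0+V_m+(\hbox{higher weights})$, where $H_0=\frac12|p|^2+r^k$ and $V_m$ is a nonzero multiple of $r^ke^{im\theta}$, $m>0$.

The apsidal angle of $H_0$ is not constant: it tends to $\pi/\sqrt{k+2}$ near circular orbits and to $\pi/2$ near radial ones. So a rational first integral of $H_0$ is constant on the real invariant tori. It is thus a function of $H_0$ and of the angular momentum $L$, rational because their generic common level is irreducible. In particular it has weight $0$.

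Let $F$ be a rational first integral independent of $H$. Its lowest component is a first integral of $H_0$, so it is $F_0=\Phi(H_0,L)$. We have $\Phi_L\neq0$, since otherwise the lowest component of $F-\Phi(H)$ would have positive weight. The weight $m$ part of $\{F,H\}=0$ is
$$\{F_m-\Phi_HV_m,H_0\}=-\Phi_L\{L,V_m\}.$$
Hence $r^ke^{im\theta}$ is the derivative, along the flow of $H_0$, of a rational function of weight $m$.

Put $s=r^2$ and $\sigma=q\cdot p$, so that
$$\sigma^2=2s(H_0-s^{k/2})-L^2,\quad \dot s=2\sigma,\quad \dot\sigma=2H_0-(k+2)s^{k/2},\quad\dot\theta=L/s.$$
The rational function has the form $e^{im\theta}(A+\sigma B)$ with $A,B\in\C(H_0,L)(s)$, and we get
$$2sA'+imLB=0,\qquad 2\sigma^2B'+\dot\sigma B+imLA/s=s^{k/2}.$$
By the first equation, the expansion of $B$ at $s=\infty$ has no constant term. If $B=O(1/s)$, the left side of the second equation is $O(s^{k/2-1})$. If $B\sim s^d$ with $d\geq1$, it is $\sim-(4d+k+2)s^{d+k/2}$. Both are impossible.
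\end{proof}

The second family is covered by \cite{CMP}, through the integrability theory of Lotka--Volterra systems. We give a direct proof of the case we need.

\begin{lem}\label{Lmon}
If $V=z^mw^l$, with $m>l\geq2$, has a rational first integral $F$ independent of $H$, then $(m,l)=(5,2)$.
\end{lem}

\begin{proof}
After rescaling time, $H=\dot z\dot w+V$, $\ddot z=-V_w$ and $\ddot w=-V_z$. On the level $H=E$ put
$$u=\frac{z\dot w}{w\dot z},\qquad y=\frac VE,\qquad D=m+1-(l+1)u,\qquad c=\frac{1-u}{D}.$$
Then $d\log y/d\log z=m+lu$ and $d\log u/d\log z=1-u+(m-lu)\,y/(y-1)$, so
\begin{equation}\label{planar}
\frac{dy}{du}=\frac{m+lu}{uD}\left(y+c-1+\frac{c(c-1)}{y-c}\right).
\end{equation}

For $E=0$ we have $d\log z=du/(uD)$ and $d\log w=du/D$. So $z,w,\dot z$ are single-valued on a finite abelian cover of $\{uD\neq0\}$. Following the orbits along a loop $\gamma$ of this cover gives an area preserving map of a section $\{u=u_0,\ H=E\}$. It is holomorphic for small $E$ and is the identity for $E=0$. Its logarithm, a formal series in $E$, is an area preserving vector field which annihilates $F$. Such a field is $gX_F$ with $X_Fg=0$, where $X_F$ is the Hamiltonian field of $F$ on the section. Any two of these fields commute, and hence so do the maps.

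Put $a=\frac1{m+1}$, $b=\frac1{l+1}$ and $Y=y\,u^{a-1}D^{2-a-b}$. Equation \eqref{planar} becomes $dY=\omega_1+\omega_2/Y+O(Y^{-2})$. With $s=au/b$ and $P=(1-a)^2-(1-b)^2s^2$, we have, up to nonzero constants,
$$\omega_1=P\,s^{a-2}(1-s)^{-a-b}ds,\qquad \omega_2=(a-bs)P\,s^{2a-3}(1-s)^{1-2a-2b}ds.$$
The maps act by $Y\mapsto Y+\int_\gamma\omega_1+Y^{-1}\int_\gamma\omega_2+\cdots$. Their commutation at order $Y^{-2}$ says that the classes of $\omega_1,\omega_2$ on the cover are dependent. A turn around $s=0$ multiplies these forms by $e^{2\pi ia}\neq e^{4\pi ia}$, so one of them is exact.

Suppose that $a+b\neq\frac12$. By the recurrence of the Beta function, the Pochhammer periods are nonzero constants times
$$\tfrac{(1-a)(b-a)}{b}\,\mathrm{B}(a-1,1-a-b),\qquad \tfrac{(2a-1)(1-a)(b-a)}{b}\,\mathrm{B}(2a-2,2-2a-2b).$$
Neither vanishes, since $0<a<b\leq\frac13$. So $a+b=\frac12$, that is, $(m-1)(l-1)=4$.
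\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Expand the given first integral at the origin, with weight $2$ for $q$ and $k$ for $p$. Each component is a rational first integral, and one of them is independent of $H$. So we may assume that the first integral is rational.

If some Darboux point has $\lambda\leq k$, Theorem \ref{T1} applies, and the polynomials in its list all appear in Theorem \ref{T4}. Assume now that all eigenvalues exceed $k$. Write $V$ as in \eqref{poly}, with $l_0+l_1\leq k$ after a reflection.

If $l_0=l_1$, then Lemma \ref{Lmon} leaves only $l_0=0,1,k/2$ and $z^5w^2$. Let $l_0<l_1$, so that $l_0<k/2$. The case $l_1=k/2$ is excluded by Lemma \ref{Lrad}, and $l_1>k/2$ by the signs in \eqref{rel}. Thus $l_1<k/2$, which gives $(l_0,l_1)=(0,1)$ for $k=3$. For $k\geq4$, (E3) bounds the left side of \eqref{rel} by $(l_1-l_0)/(k(k-2))$. Hence $(k-2l_0)(k-2l_1)\geq k(k-2)$, and again $(l_0,l_1)=(0,1)$. So $V=z^{k-1}(\kappa z+\kappa'w)$.
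\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\subsection{Reduction by rotation and scaling}\label{red}

By Euler's relation, $V(c)\neq0$ at a Darboux point. After scaling $c$ and passing to an equivalent potential, $c=(1,0,\dots,0)$ and $V(c)=1$. With $x=(q_2,\dots,q_n)$ and $y=(p_2,\dots,p_n)$, we have $V=q_1^kv(x/q_1)$, and the eigenvalues are those of $\nabla^2v(0)$. In the plane we write
$$v(\xi)=1+\frac\lambda2\xi^2+\sum_{j\geq3}u_j\xi^j.$$
The first integrals are meromorphic functions of $p$, of $q_1^{1/N}\in\C^*$ and of small $x/q_1$. We rescale time so that $2H=|p|^2+V$.

\subsection{Variational equations}

The level $2H=1$ contains the homothetic orbit $q=\varphi c$, $p=\psi c$, that is, the curve
$$\Gamma=\{\psi^2+\varphi^k=1,\ \varphi\neq0\},\qquad dt=\frac{d\varphi}\psi=-\frac2k\varphi^{1-k}d\psi.$$
Parametrize nearby orbits of this level by $q_1=\varphi(t)$. Where $\psi\neq0$, they solve the system in $(x,y)$ with time-dependent Hamiltonian
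\begin{equation}\label{redH}
\cH=\psi^2\Big(1-\sqrt{1-W/\psi^2}\Big)=\frac W2+\frac{W^2}{8\psi^2}+\cdots,
\end{equation}
where $W=|y|^2+V(\varphi,x)-\varphi^k$. In all the cases we study, $\nabla^2v(0)=\lambda\,\mathrm{Id}$, and the linearized system is
\begin{equation}\label{VE}
\dot x=y,\qquad\dot y=-Qx,\qquad Q=\tfrac\lambda2\varphi^{k-2}.
\end{equation}
In the variable $\varphi^k$, this is the hypergeometric equation with exponent differences $1/k,1/2,\delta$. Its exponents in $\varphi$ at infinity, for $k\geq3$, are $\mu_\pm=\frac{2-k}4\pm\frac{k\delta}2$, where we take $\delta>0$.

Fix a base point on $\Gamma$, and identify the $(x,y)$-space there with the space of solutions of \eqref{VE}. A loop $\gamma$, drawn so as to avoid $\psi=0$, defines a symplectic germ $h_\gamma$, its \emph{holonomy}. The jets of $h_\gamma$ are the monodromy of the higher normal variational equations.

If the linear part of $h_\gamma$ is unipotent, then $h_\gamma$ is the time-one map of a unique formal Hamiltonian $K_\gamma$ whose linearized field is nilpotent. Let $\cL$ be the set of nonzero multiples of the lowest homogeneous parts of the nonzero $K_\gamma$. Let $\pi_0$ be the group of loops with trivial linear holonomy.

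Suppose that two Hamiltonians $\cH,\tilde\cH$ differ by $\Delta+O(j+1)$, with $\Delta$ homogeneous of degree $j\geq3$ in $(x,y)$. Variation of constants gives
\begin{equation}\label{var}
\tilde K_\gamma-K_\gamma=\int_\gamma\Delta\,dt+O(j+1),\qquad\gamma\in\pi_0,
\end{equation}
where $\Delta$ is evaluated on solutions of \eqref{VE}. If the potentials differ by $q_1^{k-j}P(x)+O(|x|^{j+1})$, then $\Delta=\frac12\varphi^{k-j}P(x)$.

\subsection{Lemmas on the holonomy}\label{mono}

The first lemma is the form of the Morales--Ramis--Sim\'o theorem \cite{MRS} that we use.

\begin{lem}\label{Lcom}
If $V$ is integrable, the $K_\gamma$ Poisson commute with each other and with the restrictions of the first integrals. In particular, the elements of $\cL$ commute. For $n=2$, any two of them have the same zeros, with proportional multiplicities.
\end{lem}

\begin{proof}
The field of $H$ lies in the Lagrangian span of the fields of the $n$ first integrals, so we may take $H$ as one of them. For all but countably many energies, the other $n-1$ restrict to independent meromorphic functions on the energy level. By homogeneity we may assume this for the level $2H=1$. We obtain independent commuting meromorphic germs $f_2,\dots,f_n$ in $(x,y)$, invariant under every $h_\gamma^N$.

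Let $f=A/B$ be any germ invariant under $h_\gamma^N$. The Taylor coefficients of $(A\circ h_\gamma^m)B-A(B\circ h_\gamma^m)$ are polynomials in $m$ which vanish on $N\Z$. They vanish identically, and differentiating at $m=0$ gives $\{K_\gamma,f\}=0$.

Over the field of fractions of formal series, the fields of the $f_i$ span a Lagrangian subspace. The field of each $K_\gamma$ is orthogonal to it, hence belongs to it. So $\{K_\gamma,K_{\gamma'}\}=0$. Finally, by Euler's relation, commuting binary forms $M,M'$ of degrees $d,d'$ have $M^{d'}/M'^{\,d}$ constant.
\end{proof}

In the rest of this subsection, $n=2$ and $k\geq3$.

\begin{lem}\label{Linv}
If $V$ is integrable, the zeros of any $M\in\cL$, counted with multiplicity, are invariant under $G$.
\end{lem}

\begin{proof}
The maps $(q,p)\mapsto(\zeta q,\pm p)$, with $\zeta^k=1$, preserve the level $2H=1$ and permute its orbits. They are linear in $(x,y)$, and the quotient of $\Gamma$ by them has coordinate $\varphi^k$. Compose one of them with the transport along a path returning to the base point. This gives a germ $g$ which multiplies the area form by a constant and conjugates each $h_\gamma$ to some $h_{\gamma'}$. The linear parts $g_1$ of these germs induce $G$. Thus $M\circ g_1^{-1}\in\cL$, and this form is proportional to $M$ by Lemma \ref{Lcom}.
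\end{proof}

Equation \eqref{VE} is regular at the punctures $\varphi=0$. Let $\gamma_0\in\pi_0$ be a loop around one of them, and let $\ell$ be the line of solutions with $x=0$ at that puncture.

\begin{lem}\label{Lres}
For $j>k$, the form $R_j=\int_{\gamma_0}\varphi^{k-j}x^jdt$ vanishes on $\ell$ to order exactly $k+1$. If $V$ is not a polynomial, and $j$ is the first index greater than $k$ with $u_j\neq0$, then $R_j\in\cL$. Consequently, if $V$ is integrable and some element of $\cL$ does not vanish on $\ell$, then $V$ is a polynomial.
\end{lem}

\begin{proof}
Put the puncture at $t=0$, so that $\varphi=\pm t+\cdots$, and write $x=\alpha(1+O(t))+\beta(t+O(t^2))$. The coefficient of $\alpha^i\beta^{j-i}$ in $R_j$ is a nonzero multiple of the residue of $t^{k-i}(1+O(t))$. It is zero for $i\leq k$ and nonzero for $i=k+1$.

For a polynomial potential, $\cH$ is holomorphic at the puncture, so $h_{\gamma_0}$ is the identity. Comparing $V$ with its polynomial part by \eqref{var} gives $R_j\in\cL$. The last claim follows from Lemma \ref{Lcom}.
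\end{proof}

The next lemma is the main new obstruction. Conditions of this order were studied for $k=-1$ in \cite{CK}.

\begin{lem}\label{L34}
Suppose that $\delta$ lies in one of the last four rows of the table. If $u_3\neq0$, then $\cL$ contains a cubic form. If $u_3=0$, then $\cL$ contains a quartic form.
\end{lem}

\begin{proof}
The monodromy of \eqref{VE} on $\Gamma$ is projectively finite and has determinant $1$, so $\pi_0$ has finite index. With $W_2=y^2+Qx^2$, the terms of degrees $3$ and $4$ of \eqref{redH} are
$$\cH_3=g_3x^3,\quad g_3=\tfrac12u_3\varphi^{k-3},\qquad \cH_4=\tfrac12u_4\varphi^{k-4}x^4+\frac{W_2^2}{8\psi^2}.$$
Write $\equiv$ for equality modulo derivatives along \eqref{VE} of polynomials in $x,y$ with coefficients rational on $\Gamma$. Such derivatives have no periods on $\pi_0$. Differentiating $\varphi W_2^2/\psi$, $xy^3$ and $Qx^3y-\frac14\dot Qx^4$ gives
\begin{gather*}
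\frac{W_2^2}{\psi^2}\equiv\frac{k-2}k\big(y^4-2Qx^2y^2-3Q^2x^4\big),\\
y^4\equiv3Qx^2y^2\equiv\big(Q^2+\tfrac14\ddot Q\big)x^4.
\end{gather*}
Hence $\cH_4\equiv g_4x^4$, where
\begin{equation}\label{g4}
\begin{gathered}
g_4=\tfrac12u_4\varphi^{k-4}+\frac{k-2}{96k}\big(\ddot Q-32Q^2\big),\\
\ddot Q=\tfrac\lambda2(k-2)\Big((k-3)\varphi^{k-4}-\tfrac32(k-2)\varphi^{2k-4}\Big).
\end{gathered}
\end{equation}
Since $\lambda>0$, the coefficient of $\varphi^{2k-4}$ in $g_4$ is nonzero, whatever the value of $u_4$.

Let $j=3$ if $u_3\neq0$, and $j=4$ otherwise. By \eqref{var}, $K_\gamma=\int_\gamma g_jx^jdt+O(j+1)$ for $\gamma\in\pi_0$. Suppose that all these integrals vanish. Let $L_j$ be the monic operator of order $j+1$ in $d/dt$ which annihilates the products of $j$ solutions of \eqref{VE}. If $x_1,x_2$ are solutions with Wronskian $1$, then
$$f(t)=\frac1{j!}\int^t\big(x_1(s)x_2(t)-x_2(s)x_1(t)\big)^jg_j(s)\,ds$$
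solves $L_jf=g_j$. By our assumption, $f$ is single-valued on a finite cover of $\Gamma$, and it has moderate growth at the punctures. Averaging over this cover, and then over the symmetries $(\varphi,\psi)\mapsto(\zeta\varphi,\pm\psi)$, we get a solution
$$f=\psi^{j-3}\varphi\,\Lambda(\varphi^k),$$
with $\Lambda$ a nonzero Laurent polynomial.

Let $d$ be the top degree of $\Lambda$. At infinity, $f$ grows like $\varphi^e$ with $e=1+dk+(j-3)k/2$. Then $L_jf$ grows exactly like $\varphi^{e+(j+1)(k-2)/2}$, unless $e$ is one of the exponents $i\mu_++(j-i)\mu_-$ of $L_j$. For both values of $j$, this exception would give
$$m\delta\equiv\tfrac12-\tfrac1k\pmod 1\quad\hbox{for some }m\in\Z.$$
This is impossible for $\delta\equiv\frac12$. It is also impossible in the last three rows, where the right side has denominator $6,4,10$ for $k=3,4,5$.

Comparing with the growth $\varphi^{k-3}$ of $g_3$, or $\varphi^{2k-4}$ of $g_4$, we find $d=-1$. So $f$ has a pole at $\varphi=0$, where $L_j$ is regular, and $L_jf$ has a pole of order at least $j+2$. But $g_j$ has at most a simple pole, a contradiction.
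\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
By Lemmas \ref{Linv} and \ref{L34}, $G$ has an orbit with at most $4$ points. The octahedral and icosahedral groups have none.
\end{proof}

Two cubic cases need one more condition. It is a test for logarithmic terms at infinity, in the manner of Kovalevskaya.

\begin{lem}\label{Linf}
Let $k=3$ and let $V$ be integrable.
\begin{itemize}
\item[(i)] If $\delta=\frac12$, $u_3\neq0$ and $u_4=u_5=0$, then $u_3^2=-\frac1{108}$.
\item[(ii)] If $\delta=\frac23$, then $u_3,\dots,u_{10}$ are not all zero.
\end{itemize}
\end{lem}

\begin{proof}
Put $\epsilon=q_1^{-3}$, $\xi=q_2/q_1$, $s=dq_2/dq_1$, and let $'$ denote $q_1\,d/dq_1$. The orbits with $2H=1$ satisfy
$$\epsilon'=-3\epsilon,\qquad\xi'=s-\xi,\qquad s'=\frac{(1+s^2)\big((1+s\xi)v_\xi-3sv\big)}{2(v-\epsilon)},$$
and those with $H=0$ satisfy the same system with $\epsilon=0$. The eigenvalues at the origin are $-3$, $\mu_+-1$ and $\mu_--1$. They are $(-3,-\frac12,-2)$ in case (i) and $(-3,-\frac14,-\frac94)$ in case (ii).

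By the Poincar\'e--Dulac theorem \cite{Arn}, a holomorphic change of $(\xi,s)$, depending on $\epsilon$ and fixing the $\epsilon$-axis, turns the last two equations into
$$\xi_+'=(\mu_+-1)\xi_+,\qquad\xi_-'=(\mu_--1)\xi_-+C\xi_+^\nu,$$
with $\nu=4$ or $9$. Four turns of $q_1$ along a large circle give the holonomy $(\xi_+,\xi_-)\mapsto(\xi_+,\xi_-+8\pi iC\xi_+^\nu)$. If $C\neq0$, then $\cL$ contains a power of a linear form, which contradicts Lemma \ref{Linv}.

So $C=0$, and $\{\epsilon=\xi_-=0\}$ is an invariant curve $s=\mu_+\xi+\cdots$. The corresponding orbits fill a surface in the level $H=0$. It is invariant, hence Lagrangian, so it is a graph $p=i\nabla S$, where $S$ is homogeneous of degree $5/2$ and $\nabla S\cdot\nabla S=V$. Up to the sign of $S$,
$$\partial_1S=q_1^{3/2}\Big(1+\sum_{m\geq2}a_m\xi^m\Big),\qquad\partial_2S=q_1^{3/2}\sum_{m\geq2}b_m\xi^{m-1},$$
with $b_2=\mu_+$ and, by homogeneity, $a_m=(\frac5{2m}-1)b_m$. For $m\geq3$, the coefficient of $\xi^m$ in $\nabla S\cdot\nabla S=V$ gives
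\begin{equation}\label{HJ}
\Big(\frac5m-2+2\mu_+\Big)b_m+\sum_{i+l=m}a_ia_l+\sum_{\substack{i+l=m+2\\ i,l\geq3}}b_ib_l=u_m.
\end{equation}

In case (i), $\mu_+=\frac12$, and the equations for $m=3,4,5$ are
$$\tfrac23b_3=u_3,\qquad\tfrac14b_4+\tfrac1{64}+b_3^2=0,\qquad b_3\big(b_4-\tfrac1{48}\big)=0.$$
Thus $b_3^2=-\frac1{48}$ and $u_3^2=-\frac1{108}$.

In case (ii), $\mu_+=\frac34$ and $a_2>0$. The coefficient of $b_m$ in \eqref{HJ} is positive for $m<10$ and zero for $m=10$. Suppose that $u_3=\dots=u_{10}=0$. By induction, $b_m=0$ for odd $m<10$, and $b_m<0<a_m$ for $m=4,6,8$. The left side of \eqref{HJ} for $m=10$ is then positive, a contradiction.
\end{proof}

\subsection{Rigidity for the eigenvalues $k$ and $0$}

Here $n$ is arbitrary. For $\lambda=k$ put $\chi=\varphi$, and for $\lambda=0$ put $\chi=1$. The solutions of \eqref{VE} are $x=\chi(a+b\tau)$, where $d\tau=dt/\chi^2$ and $a,b\in\C^{n-1}$ are symplectic coordinates. Every loop is unipotent, and $K_\gamma=\frac12(b\cdot b)\int_\gamma d\tau+\cdots$.

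Let $V=V_0+q_1^{k-j}P(x)+O(|x|^{j+1})$, where $V_0$ is integrable and $P\neq0$ is homogeneous of degree $j\geq3$. Put $\eta=\varphi^{k-j}\chi^jdt$. If $V_0$ has trivial holonomy along $\gamma$, then by \eqref{var} the form
\begin{equation}\label{Mg}
M_\gamma=\int_\gamma P(a+b\tau)\,\eta=\sum_{i=0}^j\frac1{i!}(b\cdot\nabla)^iP(a)\int_\gamma\tau^i\eta
\end{equation}
is zero or belongs to $\cL$. By Lemma \ref{Lcom} applied to $V_0$, this covers every commutator $\gamma=[\gamma_1,\gamma_2]$. For such a loop and any holomorphic form $\omega$ on $\Gamma$,
\begin{equation}\label{chen}
\int_\gamma\tau\omega=\pm\Big(\int_{\gamma_1}d\tau\int_{\gamma_2}\omega-\int_{\gamma_2}d\tau\int_{\gamma_1}\omega\Big).
\end{equation}

\begin{lem}\label{Luni}
If $d\tau$ is not exact, and $\int_\gamma\tau^i\eta\neq0$ for some commutator $\gamma$ and some $i\in\{1,2\}$, then $V$ is not integrable. This is the case if the classes of $d\tau$ and $\eta$ are independent.
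\end{lem}

\begin{proof}
We have $b\cdot b\in\cL$, so integrability would give $b\cdot\nabla_aM_\gamma=0$. The part of degree $i+1$ in $b$ of this polynomial is $\frac1{i!}(b\cdot\nabla)^{i+1}P(a)\int_\gamma\tau^i\eta$. It is nonzero since $i+1\leq j$. The last claim follows from \eqref{chen}.
\end{proof}

We also record that
\begin{equation}\label{forms}
\varphi^mdt=-\tfrac2k(1-\psi^2)^{e-1}d\psi,\qquad e=\frac{m+1}k.
\end{equation}
By Section \ref{beta}, this form is not exact if $e\notin\Z$ and $e>-\frac12$. The symmetry $\varphi\mapsto\zeta\varphi$ multiplies it by $\zeta^{m+1}$.

\begin{proof}[Proof of Theorem \ref{T2}]
Take $V_0=r^k$, which agrees with $V$ up to order $2$, and suppose that $V\neq V_0$. Then $d\tau=\varphi^{-2}dt$ and $\eta=\varphi^kdt$.

If $|k|\geq3$, both forms are non-exact by \eqref{forms}, and the symmetry multiplies them by $\zeta^{-1}$ and $\zeta$. So Lemma \ref{Luni} applies.

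If $k=1$, then $d\tau=-2(1-\psi^2)^{-2}d\psi$ and $\eta=dg$, where $g$ is a cubic polynomial in $\psi$. The form $d\tau$ has residues at $\psi=\pm1$ but none at infinity, while $g\,d\tau$ has one at infinity. By \eqref{chen}, $\int_\gamma\tau^2\eta=-2\int_\gamma\tau g\,d\tau\neq0$ for some commutator, and Lemma \ref{Luni} applies again.

If $k=-1$ or $2$, then $V_0$ is the Kepler or the harmonic potential, which has $2n-1$ independent first integrals. By Lemma \ref{Lcom} its holonomy is trivial, so \eqref{Mg} applies to every loop. Also $\nabla P\cdot\nabla P\neq0$, because $P$ is real or depends on one variable.

For $k=-1$ we can take $\tau=2\psi$, and $\eta=2\,d\psi/(1-\psi^2)$. The residues at $\psi=\pm1$ give $P(a\pm2b)\in\cL$. At $b=0$, the bracket of these two forms is a nonzero multiple of $\nabla P\cdot\nabla P$. This contradicts Lemma \ref{Lcom}.

For $k=2$ we can take $\tau=-\psi/\varphi$, and $\eta=d\tau/(1+\tau^2)^2$. The residues $M_\pm$ of $P(a+b\tau)\eta$ at $\tau=\pm i$ satisfy
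$$M_+=\tfrac1{4i}P(a)+O(|b|),\qquad M_++M_-=\tfrac16(b\cdot\nabla)^3P(a)+O(|b|^4).$$
So the part of degree $2$ in $b$ of $\{M_+,M_-\}$ is a nonzero multiple of $\nabla P\cdot(b\cdot\nabla)^2\nabla P$. At $b=a$ this equals $(j-1)(j-2)\nabla P\cdot\nabla P\neq0$, again a contradiction.
\end{proof}

\begin{rem}
The reality assumption cannot be dropped for $k=2$. Let $n=4$, $z_1=q_2+iq_3$, $z_2=q_1+iq_4$ and $V=r^2+z_1^3/z_2$. The Hessian at $(1,0,0,0)$ is $2\,\mathrm{Id}$. For $H=\frac12|p|^2+V$ we have $\ddot z_i=-2z_i$, so $H$, $\dot z_1^2+2z_1^2$, $\dot z_2^2+2z_2^2$ and $z_1\dot z_2-z_2\dot z_1$ are independent first integrals in involution.
\end{rem}

\begin{lem}\label{L0}
If $n=2$, $k\geq3$, $\lambda=0$ and $V$ is integrable, then $V=q_1^k+u_kq_2^k$.
\end{lem}

\begin{proof}
The form $d\tau=dt$ is not exact, so $b^2\in\cL$. This form does not vanish on $\ell$, so $V$ is a polynomial by Lemma \ref{Lres}. Suppose that the first $j\geq3$ with $u_j\neq0$ is less than $k$, and take $V_0=q_1^k$. By \eqref{forms}, the classes of $dt$ and $\eta=\varphi^{k-j}dt$ are independent. This contradicts Lemma \ref{Luni}.
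\end{proof}

\subsection{Rigidity for finite monodromy}

We return to $n=2$, $k\geq3$, and assume that $V$ is integrable.

\begin{lem}\label{Ltet}
If $k=3$ and $\delta\in\{\frac13,\frac23\}$, then $\delta=\frac13$ and $V=q_1^3+\frac3{16}q_1q_2^2$.
\end{lem}

\begin{proof}
The orbits of $G$ have at least $4$ points, so $u_3=0$ by Lemmas \ref{Linv} and \ref{L34}. If $j>3$ is the first index with $u_j\neq0$, then $R_j\in\cL$ has a zero of order $4$, hence at least four such zeros. Thus $u_j=0$ for $3\leq j<16$, and Lemma \ref{Linf}(ii) excludes $\delta=\frac23$.

For $\delta=\frac13$, $V$ agrees with $V_0=q_1^3+\frac3{16}q_1q_2^2$ up to order $4$. By Lemma \ref{L34}, the sets $\cL$ of $V$ and $V_0$ share a quartic form $M$. Up to scaling, $V_0$ is the potential of $\frac12|p|^2+\frac{16}3q_1^3+q_1q_2^2$, which has the first integral \cite{Hie}
$$p_2^4+4q_1q_2^2p_2^2-\tfrac43q_2^3p_1p_2-\tfrac43q_1^2q_2^4-\tfrac29q_2^6.$$
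The lowest part of this integral in $(q_2,p_2)$ is a quartic form conserved by \eqref{VE}. It is proportional to $M$ by Lemma \ref{Lcom}. It reduces to $p_2^4$ when $q_2=0$, so it does not vanish on $\ell$. By Lemma \ref{Lres}, $V$ is a polynomial, and so $V=V_0$.
\end{proof}

\begin{lem}\label{Ldih}
If $\lambda=\frac{k-1}2$, then $V$ is equivalent to the third potential of \eqref{sep}, to the quartic of \eqref{exc}, or to \eqref{cub}.
\end{lem}

\begin{proof}
Put $X=(1+\psi)^{1/k}$ and $Y=(1-\psi)^{1/k}$, with $XY=\varphi$. Then $\dot X=-\frac12Y^{k-1}$ and $\dot Y=\frac12X^{k-1}$, so the solutions of \eqref{VE} are $x=aX+bY$. The group $\pi_0$ consists of the loops which close on the Fermat curve $X^k+Y^k=2$. The line $\ell$ is $a=0$ or $b=0$.

The group $G$ is generated by $(a,b)\mapsto(\zeta a,b)$ and $(a,b)\mapsto(b,a)$. Its orbits are $\{ab=0\}$, the two sets $\{a^k=\pm b^k\}$, and sets of $2k$ points. Lemmas \ref{Linv} and \ref{L34} leave three cases.

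\medskip\noindent\emph{Case 1: $k=3$, $u_3\neq0$, and $\cL$ contains one of $a^3\pm b^3$.} By Lemma \ref{Lres}, $V$ is a polynomial. Lemma \ref{Linf}(i) gives \eqref{cub}, up to the reflection $q_2\mapsto-q_2$.

\medskip\noindent\emph{Case 2: $k=4$, $u_3=0$, and $\cL$ contains one of $a^4\pm b^4$.} Again $V$ is a polynomial. No $K_\gamma$ has a term in $a^2b^2$, so $g_4\varphi^2dt$ is exact. Here \eqref{g4} gives $g_4=\frac12u_4+\frac1{128}(1-15\varphi^4)$. Since $d(\varphi^3\psi)=(3\varphi^2-5\varphi^6)dt$, the form $(\frac12u_4-\frac1{16})\varphi^2dt$ is exact. By \eqref{forms}, $u_4=\frac18$. So $8V$ is the quartic of \eqref{exc}.

\medskip\noindent\emph{Case 3: $u_3=0$ and $(ab)^2\in\cL$.} For $\gamma\in\pi_0$ we have
$$K_\gamma=\alpha(\gamma)(ab)^2+O(5),\qquad\alpha(\gamma)=6\int_\gamma g_4\varphi^2dt,$$
and $\alpha$ is not identically zero. Also $\alpha(\gamma_0)=0$. Indeed, $\cH_4$ is holomorphic at the puncture if $k\geq4$, while for $k=3$ its period is a multiple of $R_4$, which is a fourth power.

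The third potential of \eqref{sep} has the first integral
$$p_2(q_1p_2-q_2p_1)-q_2^2\,\frac{(q_1+r)^k+\kappa(q_1-r)^k}r$$
for the Hamiltonian $\frac12|p|^2+V$. Let $V_\kappa$ be this potential divided by $2^{k+1}$. It has $\lambda=\frac{k-1}2$ and $u_3=0$. The lowest part of its first integral is a nonzero quadratic form invariant under the monodromy $(a,b)\mapsto(\zeta a,\zeta^{-1}b)$, hence a multiple of $ab$. So the quartic parts of the $K_\gamma$ of $V_\kappa$ are also multiples of $(ab)^2$.

The function $(q_1-r)^{k+1}$ vanishes to order exactly $2k+2$ in $q_2$. We can therefore choose $\kappa$ so that $V_\kappa$ and $V$ have the same coefficient $u_{2k+2}$. Suppose that $V\neq V_\kappa$, and let $j$ be the first order at which they differ. Then $j\geq4$ and $j\neq2k+2$. Put $M_\gamma=\int_\gamma\varphi^{k-j}x^jdt$. We claim that
\begin{equation}\label{key}
\alpha(\gamma)\{ab,M_{\gamma'}\}=\alpha(\gamma')\{ab,M_\gamma\},\qquad\gamma,\gamma'\in\pi_0.
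\end{equation}
For $j=4$, both sides vanish, since $M_\gamma$ is a multiple of $(ab)^2$ by \eqref{var}. For $j\geq5$, subtract the relations $\{K_\gamma,K_{\gamma'}\}=0$ of $V$ and of $V_\kappa$, and take the terms of degree $j+2$ using \eqref{var}.

If $j>k$, take $\gamma'=\gamma_0$ and $\alpha(\gamma)\neq0$. Then $R_j$ commutes with $ab$, so it is a multiple of $(ab)^{j/2}$. Lemma \ref{Lres} gives $j/2=k+1$, which was excluded.

If $j\leq k$, take the coefficient of $a^j$ in \eqref{key}. It shows that, on the Fermat curve, the class of
$$\omega=\varphi^{k-j}X^jdt=-\tfrac2k(1+\psi)^{1/k}(1-\psi)^{(1-j)/k}d\psi$$
is a multiple of the class of $g_4\varphi^2dt$. The automorphism $X\mapsto\zeta X$ multiplies these forms by $\zeta$ and $\zeta^{-1}$. Since $k\geq3$, $\omega$ must be exact. But its Pochhammer period is a nonzero multiple of $\mathrm{B}\big(1+\frac1k,1+\frac{1-j}k\big)>0$. This contradiction shows that $V=V_\kappa$.
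\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The possible eigenvalues are listed in (E2). Theorem \ref{T2} treats $\lambda=k$, Lemma \ref{L0} treats $\lambda=0$, Lemma \ref{Ldih} treats $\lambda=\frac{k-1}2$, and Lemma \ref{Ltet} treats the two tetrahedral values.
\end{proof}

\section{Conclusion}

The higher-dimensional generalization suggested in \cite{C13} holds, and the question asked there about positive degrees is answered for every $k\geq3$. For planar homogeneous polynomials the classification is now complete. In particular, none of the new polynomial candidates of \cite{BCS} outside the list of Theorem \ref{T4} is integrable.

Some cases remain open. We have not classified the non-polynomial real analytic planar potentials of degrees $0$, $1$ and $2$, because Lemma \ref{L34} and the dihedral analysis need $k\geq3$; see \cite{DM} for conditions in degree $2$. Nor have we classified the non-polynomial complex potentials whose eigenvalues all exceed $k$, although Proposition \ref{P1} applies to them when $k\geq3$. In dimension $n\geq3$, positive degrees and multiple Darboux points with some eigenvalue different from $k$ would require further work.

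\end{document}
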